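# Stable point configurations with Riesz potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ points on the sphere $\mathbb S^d$, $d\ge2$, which repel each other through the kernel $|x|^{-\lambda}$, or through the logarithmic kernel if $\lambda=0$. We prove that for $0\le\lambda\le d$ all local minimizers of the energy become uniformly distributed and asymptotically optimal as $N\to\infty$. This includes the Thomson problem. For $\lambda>d$ their energy is within a constant factor of the minimum, and asymptotically this factor tends to one as $\lambda\downarrow d$. At the critical exponent the proof identifies the Riesz interaction with a quadratic diffusion. It also gives the convergence of a particle JKO scheme to the porous medium equation.

## 1. Introduction

Let $d\ge2$. For a configuration $X=(x_1,\dots,x_N)$ of $N\ge3$ distinct points of the unit sphere $\mathbb S^d\subset\mathbb R^{d+1}$, we consider the energies
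$$
E_\lambda(X)=\sum_{i\ne j}|x_i-x_j|^{-\lambda}\quad(\lambda>0),\qquad E_0(X)=-\sum_{i\ne j}\log|x_i-x_j| .
$$
All such sums run over ordered pairs. The case $d=2$, $\lambda=1$ is the Thomson problem. We write $\mathcal E_\lambda(N)$ for the minimum, $\mu_X=\frac1N\sum_i\delta_{x_i}$ for the empirical measure, and $\sigma$ for the uniform probability measure. If $\lambda<d$, we denote by $\mathcal I_\lambda$ the mean of the kernel with respect to $\sigma\otimes\sigma$.

Global minimizers have been studied at length, see [5]. They equidistribute for every $\lambda\ge0$. The difference $\mathcal I_\lambda N^2-\mathcal E_\lambda(N)$ has exact order $N^{1+\lambda/d}$ for $0<\lambda<d$, and $N\log N$ for $\lambda=0$. The minimum has order $N^2\log N$ for $\lambda=d$ and $N^{1+\lambda/d}$ for $\lambda>d$ [9, 15]. For recent progress on the next terms on $\mathbb S^2$, see [21, 24].

Descent algorithms, however, find local minimizers, whose number appears to grow exponentially with $N$ [8].

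**Definition 1.1.** A configuration is *stable* for an energy if the gradient of the energy vanishes there and its Hessian is positive semidefinite.

Every local minimizer is stable. The computations of Erber and Hockney [8] and of Calef, Griffiths, Schulz, Fichtl and Hardin [6] suggest that stable configurations are nearly uniform and nearly optimal. The classical proofs do not apply to them, since they compare a minimizer with a distant competitor. On closed curves, for $\lambda>1$, the claim holds for all critical points by a theorem of Hardin, Saff, Shu and Tadmor [10]. For $d\ge2$ it fails for critical points, as equally spaced points on a great circle show. There are results on local minimizers of continuum interaction energies [4], but we know of no earlier proof of the claim for stable point configurations with $d\ge2$.

Our first result covers the integrable kernels.

**Theorem 1.1.** *Let $0\le\lambda<d$. There is $C=C(d,\lambda)$ such that every stable configuration for $E_\lambda$ satisfies*
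$$
|E_\lambda(X)-\mathcal I_\lambda N^2|\le
\begin{cases}CN^{1+\lambda/d}&\text{if }\lambda>0,\\ CN\log N&\text{if }\lambda=0.\end{cases}
$$
*Along any sequence of stable configurations with $N\to\infty$, the empirical measures converge weakly to $\sigma$.*

These orders cannot be improved, since global minimizers attain them. For the Thomson problem the proof gives $N^2-CN^{3/2}\le E_1(X)\le N^2$.

The main difficulty lies at the critical exponent, where the inequality behind Theorem 1.1 becomes trivial. Write $\lambda=d-2s$, so that the kernel is a Riesz potential of order $s$. Huang, Mainini, Vázquez and Volzone [12] exploit the fact that, as $s\to0$, the Riesz interaction behaves like a quadratic diffusion. They show that along densities converging strongly in $L^2$, the energy and its symmetrized first variation tend to those of $\frac12\int\rho^2$ [12, Lemmas 3.8 and 4.14]. For their evolution problem they obtain the strong convergence by differentiating the energy along the heat flow, following [18]. We carry this idea over to sums of Dirac masses, with stability in place of minimality.

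**Theorem 1.2.** *Let $\lambda_N\to d$, and let $X_N$ be a stable $N$-point configuration for $E_{\lambda_N}$. Then $\mu_{X_N}\to\sigma$ weakly and $E_{\lambda_N}(X_N)/\mathcal E_{\lambda_N}(N)\to1$. If $\lambda_N=d$ and $B_1$ is the unit ball of $\mathbb R^d$, then*
$$
\frac{E_d(X_N)}{N^2\log N}\to\frac{|B_1|}{|\mathbb S^d|}.
$$

Here and below, $N$ may run through any infinite set of integers. Beyond the critical exponent we obtain the optimal order of growth.

**Theorem 1.3.** *For $\lambda>d$, every stable configuration satisfies $E_\lambda(X)\le C(d,\lambda)\,\mathcal E_\lambda(N)$. Moreover,*
$$
\Lambda(\lambda):=\limsup_{N\to\infty}\ \sup_{X\text{ stable}}\frac{E_\lambda(X)}{\mathcal E_\lambda(N)}\longrightarrow1\qquad\text{as }\lambda\downarrow d .
$$

The same analysis applies to an evolution problem. For distinct points of $\mathbb R^d$, let
$$
\mathcal G_N(X)=\frac1{2|B_1|N^2\log N}\sum_{i\ne j}|x_i-x_j|^{-d}.
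$$
We use the scheme of Jordan, Kinderlehrer and Otto [14], but do not require global minimization. Given $X^0$ and $\tau>0$, let $X^k$ be any stable configuration for
$$
\Psi_k(X)=\mathcal G_N(X)+\frac{|X-X^{k-1}|^2}{2N\tau}\qquad\text{such that}\qquad\Psi_k(X^k)\le\Psi_k(X^{k-1}).\tag{1.1}
$$
A global minimizer of $\Psi_k$ is one admissible choice.

**Theorem 1.4.** *Let $\tau=\tau_N\to0$ with $N^{2/d}\tau_N\to\infty$. Assume that $\mathcal G_N(X^0)+|X^0|^2/N$ is bounded and that $\mu_{X^0}\to\rho^0$ narrowly. Then, for every $t\ge0$, the measures $\mu_{X^{\lceil t/\tau\rceil}}$ converge narrowly to $\rho(t)$, where $\rho$ is the gradient flow solution of*
$$
\partial_t\rho=\tfrac12\Delta\rho^2,\qquad\rho(0)=\rho^0.\tag{1.2}
$$

Neither regularity of $\rho$ nor convergence of the initial energies is assumed. In dimension one, porous medium equations were derived from hypersingular Riesz flows in continuous time by Oelschläger [20] and by McSwiggen and Serfaty [19]. For mollified interactions, see [3, 20].

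### Plan of the paper

Section 2 proves Theorem 1.1. In Section 3 we bound the energy of very close pairs and deduce the first part of Theorem 1.3. Section 4 treats the limit $s\to0$ and completes Theorems 1.2 and 1.3. The evolution problem is the subject of Section 5, and Section 6 lists what remains open. Two technical lemmas are proved in the Appendix.

## 2. Stable configurations for integrable kernels

We average the second variation over a rotation invariant family of deformations, in the spirit of Lawson and Simons [16]. Our deformations twist the sphere, turning each parallel by its own angle. For $\alpha>-d$ let
$$
D_\alpha=\sum_{i\ne j}|x_i-x_j|^\alpha,\qquad \bar D_\alpha=\iint|x-y|^\alpha\,d\sigma(x)\,d\sigma(y).
$$

**Lemma 2.1.** *Let $\lambda\ge0$, let $X$ be stable for $E_\lambda$, and let $\lambda\le\kappa<\min\{\lambda+2,d\}$. Then*
$$
\frac{D_{-\kappa}}{\bar D_{-\kappa}}\le\frac{D_{2-\kappa}}{\bar D_{2-\kappa}}.\tag{2.1}
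$$

*Proof.* Let $n,n',n''\in\mathbb R^{d+1}$ be orthonormal. Set $\Omega=n'\otimes n''-n''\otimes n'$, and let $\Pi=-\Omega^2$ be the projection onto the span of $n',n''$. Given real numbers $\theta_i$, move the points along $e^{t\theta_i\Omega}x_i$. At $t=0$, the squared distance between points $i$ and $j$ has first derivative $2(\theta_i-\theta_j)\,x_i\cdot\Omega x_j$ and second derivative $2(\theta_i-\theta_j)^2\,x_i\cdot\Pi x_j$. Stability therefore gives
$$
\sum_{i\ne j}\frac{(\theta_i-\theta_j)^2}{|x_i-x_j|^{\lambda+2}}\left[(\lambda+2)\frac{(x_i\cdot\Omega x_j)^2}{|x_i-x_j|^2}-x_i\cdot\Pi x_j\right]\ge0.\tag{2.2}
$$

Let $\beta=\lambda+2-\kappa\in(0,2]$. We may replace $(\theta_i-\theta_j)^2$ in (2.2) by $|n\cdot(x_i-x_j)|^\beta$. For $\beta=2$, take $\theta_i=n\cdot x_i$. For $\beta<2$, add the inequalities for $\theta_i=\cos(k\,n\cdot x_i)$ and $\theta_i=\sin(k\,n\cdot x_i)$, and integrate over $k>0$ against $k^{-1-\beta}dk$.

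We now average over all orthonormal triples. For a fixed pair, set $z=x_i-x_j$ and $m=(x_i+x_j)/2$. These vectors are orthogonal, so we choose coordinates with $z=|z|e_1$ and $m=|m|e_2$. We have
$$
|m|^2=1-\tfrac14|z|^2,\qquad x_i\cdot\Omega x_j=z\cdot\Omega m,\qquad x_i\cdot\Pi x_j=|\Pi m|^2-\tfrac14|\Pi z|^2.
$$
For fixed $n$, the mean of $\Pi$ is $\frac2d(I-n\otimes n)$, and the mean of $(e_1\cdot\Omega e_2)^2$ is $\frac2{d(d-1)}(1-n_1^2-n_2^2)$. Under the probability measure proportional to $|n_1|^\beta d\sigma(n)$, the means of $n_1^2$ and $n_2^2$ are $\frac{1+\beta}{d+1+\beta}$ and $\frac1{d+1+\beta}$. Hence the weighted means of
$$
(e_1\cdot\Omega e_2)^2,\qquad|\Pi e_2|^2,\qquad|\Pi e_1|^2
$$
are in the ratio $1:(d+\beta):d$. Up to a positive factor depending only on $d$ and $\beta$, the pair contributes
$$
|z|^{-\kappa}\Big[(\kappa-d)|m|^2+\frac d4|z|^2\Big]=-(d-\kappa)|z|^{-\kappa}+\frac{2d-\kappa}4|z|^{2-\kappa}.
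$$
Thus $4(d-\kappa)D_{-\kappa}\le(2d-\kappa)D_{2-\kappa}$. Finally, $|x-y|^2/4$ has the $\mathrm{Beta}(\frac d2,\frac d2)$ law under $\sigma\otimes\sigma$, so that $\bar D_{2-\kappa}/\bar D_{-\kappa}=4(d-\kappa)/(2d-\kappa)$. ∎

To use (2.1), we expand both sides in Gaussians. By the Funk–Hecke formula, the kernel $e^{-t|x-y|^2}$ acts on spherical harmonics of degree $k$ as multiplication by
$$
\gamma_k(t)=\Gamma(\tfrac{d+1}2)\,e^{-2t}\,t^{-\frac{d-1}2}I_{k+\frac{d-1}2}(2t)>0,
$$
where $I_\nu$ is the modified Bessel function. Each ratio $\gamma_{k+1}/\gamma_k$ is strictly increasing. Indeed, $I_{\nu+1}/I_\nu$ is the logarithmic derivative of the strictly log-convex function $t\mapsto\int_{-1}^1e^{ty}(1-y^2)^{\nu-1/2}dy$.

Set $Q(t)=\sum_{i\ne j}e^{-t|x_i-x_j|^2}-N^2\gamma_0(t)$. The addition formula gives
$$
Q(t)+N=\sum_{k\ge1}y_k\gamma_k(t),\tag{2.3}
$$
with coefficients $y_k\ge0$ independent of $t$. Since $\gamma_0(t)\le Ct^{-d/2}$, the negative part of $Q$ satisfies $Q_-\le\min\{N,CN^2t^{-d/2}\}$. Consequently, for $0<\kappa<d$,
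$$
D_{-\kappa}-\bar D_{-\kappa}N^2=\frac1{\Gamma(\frac\kappa2)}\int_0^\infty Q\,t^{\frac\kappa2-1}dt,\qquad\int_0^\infty Q_-\,t^{\frac\kappa2-1}dt\le\frac{C_d\,N^{1+\kappa/d}}{\kappa(d-\kappa)}.\tag{2.4}
$$
For $0<\alpha<2$ we likewise have $D_\alpha-\bar D_\alpha N^2=-c_\alpha\int_0^\infty(Q+N)\,t^{-1-\alpha/2}dt\le0$. Also $D_0\le N^2$. So under the assumptions of Lemma 2.1,
$$
D_{-\kappa}\le\bar D_{-\kappa}N^2\qquad\text{if }0<\kappa\le2.\tag{2.5}
$$

**Proof of Theorem 1.1.** For $\lambda>0$ the lower bound follows from (2.4). If $0<\lambda\le2$, the upper bound is (2.5) with $\kappa=\lambda$.

Let $\lambda=0$, and take $\kappa=1/\log N$. By (2.4) and (2.5),
$$
\int_{1/N}^\infty|Q|\frac{dt}t\le\sqrt e\int_0^\infty|Q|\,t^{\frac\kappa2-1}dt\le2\sqrt e\int_0^\infty Q_-\,t^{\frac\kappa2-1}dt\le CN\log N.
$$
Frullani's formula gives $E_0(X)-\mathcal I_0N^2=\frac12\int_0^\infty(Q+Ne^{-t})\,dt/t$. On $(0,1/N)$ we have $|Q+Ne^{-t}|\le CN^2t$, and the estimate follows.

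Let now $2<\lambda<d$, and put $p(t)=t^{\lambda/2-1}$. Define $t_0>0$ by
$$
\int_0^\infty\gamma_0\,p\,(1-t_0/t)\,dt=0.
$$
Since $\Gamma(\frac\kappa2)\bar D_{-\kappa}=\int_0^\infty\gamma_0\,t^{\kappa/2-1}dt$, inequality (2.1) with $\kappa=\lambda$ reads
$$
A\le t_0B,\qquad\text{where}\quad A=\int_0^\infty Qp\,dt,\quad B=\int_0^\infty Qp\,\frac{dt}t.
$$
As $\gamma_1/\gamma_0$ is strictly increasing, $\int_0^\infty\gamma_1p\,(1-t_0/t)\,dt>0$. Hence there are $T_0>t_1>t_0$, depending only on $d$ and $\lambda$, such that for $k=1$
$$
\int_0^T\gamma_k\,p\,(1-t_1/t)\,dt\ge0\qquad\text{for all }T\ge T_0.
$$
This extends to every $k\ge1$, because $\gamma_k/\gamma_1$ is positive and nondecreasing, while $1-t_1/t$ changes sign only once, from negative to positive.

Take $T=\max\{T_0,N^{2/d}\}$. Using (2.3) on $(0,T)$ and (2.4) on $(T,\infty)$, we find
$$
A-t_1B\ge-N\int_0^Tp\,dt-\int_T^\infty Q_-\,p\,dt\ge-CN^{1+\lambda/d}.
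$$
Together with $A\le t_0B$, this gives $(1-t_0/t_1)A\le CN^{1+\lambda/d}$, which is the upper bound.

In all cases, lower semicontinuity shows that every weak limit of the empirical measures has continuum energy at most $\mathcal I_\lambda$. The only such probability measure is $\sigma$ [5, Chapter 4]. ∎

## 3. The energy of close pairs

In this section the points lie in $\mathbb R^d$. We write $x_{ij}=x_i-x_j$ and $V(x)=c_0|x|^{-\lambda}$, with $c_0,\lambda>0$. The constants in the next two lemmas do not depend on $N$ or $c_0$, and they are locally uniform in $\lambda$.

Fix $\phi\in C_c^\infty(B_1)$ with $\int|\nabla\phi|^2=1$. For $0<\ell\le1$, set $\phi_i(z)=\ell^{1-d/2}\phi((x_i-z)/\ell)$. By scaling and Plancherel's theorem,
$$
\int\phi_i^2\,dz=C\ell^2,\qquad c\min\{|x_{ij}|,\ell\}^2\le\int(\phi_i-\phi_j)^2dz\le C\min\{|x_{ij}|,\ell\}^2.\tag{3.1}
$$
For $\nu=\sum_{i=1}^Nm_i\delta_{x_i}$ with $m_i\ge0$, we define the energy, the total force, and the instability at scale $\ell$:
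$$
\mathcal H=\frac12\sum_{i\ne j}m_im_jV(x_{ij}),\qquad\mathcal A=\sum_i\Big|\sum_{j\ne i}m_im_j\nabla V(x_{ij})\Big|,\qquad\mathcal B_\ell=\int\psi(z)\,dz,
$$
where
$$
\psi(z)=\max_{|e|=1}\Big(\frac12\sum_{i\ne j}m_im_j\,\partial_e^2V(x_{ij})\,(\phi_i(z)-\phi_j(z))^2\Big)_-.
$$

We use Serre's compensated integrability inequality [22]. If $T$ is a smooth, compactly supported field of positive semidefinite symmetric matrices on $\mathbb R^d$, then
$$
\int(\det T)^{\frac1{d-1}}dz\le C_d\,\|\operatorname{div}T\|_{L^1}^{\frac d{d-1}}.\tag{3.2}
$$
Stability prevents the stress from acting in only a few directions, as it would in a compressed chain of points. This lets the determinant control the trace.

**Lemma 3.1.** *For $0<\ell\le1$,*
$$
\sum_{0<|x_{ij}|\le\ell}m_im_jV(x_{ij})\le C\big(\mathcal B_\ell+N^{1/d}\ell\,\mathcal A\big).
$$

*Proof.* Let $\eta(x)=\ell^{-d}|\nabla\phi(x/\ell)|^2$ and
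$$
Z_{ij}=\frac\lambda2\,m_im_jV(x_{ij})\,\frac{x_{ij}\otimes x_{ij}}{|x_{ij}|^2}.
$$
Define
$$
\Sigma(z)=\sum_{i\ne j}Z_{ij}\frac{(\phi_i-\phi_j)^2}{|x_{ij}|^2},\qquad T(z)=\sum_{i\ne j}Z_{ij}\int_0^1\eta(x_j+tx_{ij}-z)\,dt.
$$
The field $T$ is a mollification of the stress tensor of Irving and Kirkwood [13]. Jensen's inequality gives $0\le\Sigma\le T$. Integrating along each segment, we obtain
$$
\operatorname{div}T(z)=\sum_i\eta(x_i-z)\sum_{j\ne i}m_im_j\nabla V(x_{ij}),
$$
so that $\|\operatorname{div}T\|_{L^1}\le\mathcal A$.

Since $\partial_e^2V(x)=\lambda V(x)|x|^{-4}\big((\lambda+2)(e\cdot x)^2-|x|^2\big)$, the expression in parentheses in the definition of $\psi$ equals $(\lambda+2)\,e\cdot\Sigma e-\operatorname{tr}\Sigma$. Choosing for $e$ an eigenvector for the least eigenvalue of $\Sigma(z)$ gives
$$
\operatorname{tr}\Sigma\le\psi+(\lambda+2)(\det T)^{1/d}.
$$
The field $\Sigma$ vanishes outside $\bigcup_iB_\ell(x_i)$, a set of measure at most $CN\ell^d$. We integrate over this set and use Hölder's inequality and (3.2):
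$$
\int\operatorname{tr}\Sigma\,dz\le\mathcal B_\ell+C(N\ell^d)^{1/d}\mathcal A.
$$
The lower bound in (3.1) concludes the proof. ∎

To treat the sphere and the whole space together, we introduce for $0<q\le1$ the weighted energy
$$
\mathcal G(X)=\frac12\sum_{i\ne j}g_{ij},\qquad g_{ij}=\frac{q^2}{N^2}\,b(x_i)\,b(x_j)\,V(x_{ij}),\tag{3.3}
$$
where either $b\equiv1$ or $b(x)=\big(\frac{1+|x|^2}2\big)^{\lambda/2}$. With the second weight, $\mathcal G$ is $c_0q^2E_\lambda/(2N^2)$ written in stereographic coordinates. Stability does not depend on the choice of coordinates.

The following localization lemma is proved in the Appendix.

**Lemma 3.2.** *Suppose that $\sum_i|\nabla_{x_i}\mathcal G(X)|\le\Theta_1$ and $D^2\mathcal G(X)\ge-\frac{\Theta_2}NI$, with $\Theta_1,\Theta_2\ge0$. Let $\zeta\in C_c^\infty(\mathbb R^d)$ satisfy $0\le\zeta\le1$, and take $m_i=q\,\zeta(x_i)b(x_i)/N$. Then*
$$
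\mathcal H\le\mathcal G,\qquad\mathcal A\le\Theta_1+C_\zeta\,\mathcal G,\qquad\mathcal B_\ell\le C_\zeta\,(\Theta_2\ell^2+\ell\,\mathcal G).
$$

**Proof of the first assertion of Theorem 1.3.** Let $X\subset\mathbb S^d$ be stable. For $0<t\le1/3$, let $E^{\le t}$ be the part of $E_\lambda(X)$ coming from pairs at distance at most $t$.

Project stereographically from two antipodal poles which are not in $X$. Each such pair is mapped into $B_2$ by at least one of the projections, and its images are then at distance at most $3t$. Apply Lemmas 3.1 and 3.2 in both charts, with $\Theta_1=\Theta_2=0$, $\ell=3t$ and $\zeta=1$ on $B_2$. This gives
$$
E^{\le t}\le CN^{1/d}t\,E_\lambda(X).\tag{3.4}
$$

Let $n(t)$ count the ordered pairs at distance at most $t$, including those with $i=j$. Then $n(t)\le N+t^\lambda E^{\le t}$. Moreover, $n(2^kt)\le C2^{kd}n(t)$. To see this, cut the sphere by a grid of cubes of diameter $t$. Each cell lies within distance $2^kt$ of at most $C2^{kd}$ cells, and the product of two occupation numbers is at most the mean of their squares.

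Summing over dyadic distances, and using $\lambda>d$ and (3.4), we get
$$
E_\lambda(X)\le E^{\le t}+Ct^{-\lambda}n(t)\le CNt^{-\lambda}+CN^{1/d}t\,E_\lambda(X).
$$
Taking for $t$ a small fixed multiple of $N^{-1/d}$ yields $E_\lambda(X)\le CN^{1+\lambda/d}$. We conclude because $\mathcal E_\lambda(N)\ge cN^{1+\lambda/d}$ [15]. ∎

## 4. Asymptotic behavior of stable configurations as $s\to0$

From now on $\lambda=d-2s$, where $s=s_N\to0$ may have either sign or vanish. Let $G_r(x)=(4\pi r)^{-d/2}e^{-|x|^2/4r}$. We normalize the kernel by
$$
V(x)=\int_0^\infty G_r(x)\,w(r)\frac{dr}r=\frac{\Gamma(\frac d2-s)}{4^s\pi^{d/2}L}\,|x|^{2s-d},\tag{4.1}
$$
where
$$
w(r)=\frac{r^s}L,\qquad L=\int_{N^{-2/d}}^1r^{s-1}dr.
$$
Truncating such a superposition is a familiar way of handling point masses when $\lambda<d$, see for instance [11]. For $s=0$ we have $V(x)=|x|^{-d}/(|B_1|\log N)$.

Let $\delta$ be the maximum of $w$ on $[N^{-2/d},1]$. It equals $|s|/(1-N^{-2|s|/d})$, understood as a limit if $s=0$. Hence
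$$
|s|\le\delta\le|s|+\frac d{2\log N},\qquad\delta\to0,\qquad V(x)\le C\delta|x|^{-\lambda}.\tag{4.2}
$$

We need a version of Allard's strong constancy lemma [1]. The Appendix gives the proof, following De Philippis and Rindler [7].

**Lemma 4.1.** *Let $P_N\ge0$ be bounded in $L^1(\mathbb R^d)$. Suppose that, for some $\eta_N\to0$,*
$$
\Big|\int P_N\operatorname{div}\xi\,dx\Big|\le\eta_N\|\nabla\xi\|_\infty+C\|\xi\|_\infty\qquad\text{for all }\xi\in C_c^\infty(\mathbb R^d;\mathbb R^d).
$$
*Then $(P_N)$ is relatively compact in $L^1_{loc}(\mathbb R^d)$.*

The next result is the counterpart of [12, Lemmas 3.8 and 4.14] for point masses. We set
$$
\mathcal S(\xi)=-\frac12\sum_{i\ne j}m_im_j\nabla V(x_{ij})\cdot(\xi(x_i)-\xi(x_j)),
$$
and note that $|\mathcal S(\xi)|\le\mathcal A\|\xi\|_\infty$.

**Proposition 4.2.** *Let $\nu_N=\sum_{i=1}^Nm_i\delta_{x_i}$, with $0\le m_i\le C/N$, be supported in a fixed ball $B_R$ and converge weakly to $\nu$. Assume that $\mathcal H+\mathcal A\le C$ and that $\sup_{\ell\le N^{-1/d}}\mathcal B_\ell\to0$. Then $\nu$ has a density $\rho\in L^2(\mathbb R^d)$, and for every $\xi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$,*
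$$
\mathcal H\to\frac12\int\rho^2dx,\qquad\mathcal S(\xi)\to\frac12\int\rho^2\operatorname{div}\xi\,dx.
$$

*Proof.* Since the limits are prescribed, we may pass to subsequences.

*Step 1: removal of the smallest scales.* Put
$$
M=\delta^{-1/(4d)},\qquad\ell=N^{-1/d}/M,\qquad\varepsilon=\ell^2/M^2.
$$
Then $M\to\infty$, and (4.2) gives $w\le2\delta$ on $[\varepsilon/2,1]$ for large $N$. Let $\omega$ be the measure $w(r)\,dr/r$ on $[\varepsilon,1]$. Its total mass $|\omega|$ tends to $1$, and $\omega([r_0,1])\to0$ for every fixed $r_0>0$.

The substitution $t=|x|^2/4r$ shows that
$$
\int_0^{2\varepsilon}G_r(x)\,w(r)\frac{dr}r\le C\min\{1,\varepsilon|x|^{-2}\}V(x).
$$
We use Lemma 3.1 for the pairs at distance at most $\ell$, and obtain
$$
\mathcal N:=\sum_{i\ne j}m_im_j\int_0^{2\varepsilon}G_r(x_{ij})\,w(r)\frac{dr}r\le C\Big(\mathcal B_\ell+\frac{\mathcal A}M+\frac{\mathcal H}{M^2}\Big)\to0.\tag{4.3}
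$$
The diagonal terms above scale $\varepsilon/2$ are small as well:
$$
\sum_im_i^2\int_{\varepsilon/2}^1G_r(0)\,w(r)\frac{dr}r\le\frac{C\delta}{N\varepsilon^{d/2}}=C\sqrt\delta.\tag{4.4}
$$
The scales $r>1$ contribute $O(\delta)$ to $\mathcal H$. Define
$$
u_r=G_{r/2}*\nu_N,\qquad a(r)=\|u_r\|_2^2=\sum_{i,j}m_im_jG_r(x_{ij}),\qquad P_N=\int u_r^2\,d\omega(r).
$$
We have shown that
$$
\int P_N\,dx=\int a\,d\omega=2\mathcal H+o(1).\tag{4.5}
$$

*Step 2: dissipation along the heat flow.* We have $a'(r)=-\|\nabla u_r\|_2^2\le0$. By (4.3) and (4.4),
$$
w(\varepsilon)a(\varepsilon)\le C\int_{\varepsilon/2}^\varepsilon a\,w\,\frac{dr}r\to0.
$$
Since $w'=sw/r$, an integration by parts gives
$$
\int r\|\nabla u_r\|_2^2\,d\omega\le w(\varepsilon)a(\varepsilon)+s\int a\,d\omega\to0.\tag{4.6}
$$

*Step 3: compactness of $P_N$.* By (4.1), $\mathcal S(\xi)=\int_0^\infty S_r\,w(r)\,dr/r$, where
$$
S_r=-\frac12\sum_{i\ne j}m_im_j\nabla G_r(x_{ij})\cdot(\xi(x_i)-\xi(x_j))=-\int\big(G_{r/2}*(\xi\nu_N)\big)\cdot\nabla u_r\,dx.
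$$
Since $|x||\nabla G_r(x)|\le CG_{2r}(x)$, the scales outside $[\varepsilon,1]$ contribute at most $C(\mathcal N+\delta)\|\nabla\xi\|_\infty$. For the remaining scales, we use
$$
|G_{r/2}*(\xi\nu_N)-\xi u_r|\le C\|\nabla\xi\|_\infty\sqrt r\,u_{2r}
$$
and $\|u_{2r}\|_2\le\|u_r\|_2$ to obtain
$$
\Big|S_r-\frac12\int u_r^2\operatorname{div}\xi\,dx\Big|\le C\|\nabla\xi\|_\infty\|u_r\|_2\,\sqrt r\,\|\nabla u_r\|_2.
$$
The Cauchy–Schwarz inequality in $L^2(\omega)$, with (4.5) and (4.6), now gives
$$
\Big|\mathcal S(\xi)-\frac12\int P_N\operatorname{div}\xi\,dx\Big|\le\eta_N\|\nabla\xi\|_\infty,\tag{4.7}
$$
where $\eta_N\to0$ does not depend on $\xi$. So Lemma 4.1 applies.

Outside $B_{R+1}$ we have $u_r\le Cr$, hence $\int_{|x|>R+1}P_N\,dx\le C\delta$. Along a subsequence, therefore, $P_N\to P$ in $L^1(\mathbb R^d)$ and $\sqrt{P_N}\to\sqrt P$ in $L^2(\mathbb R^d)$.

*Step 4: identification of $P$.* The functions $\bar u=\int u_r\,d\omega$ converge weakly to $\nu$, and $\bar u\le\sqrt{|\omega|P_N}$. Thus $\nu=\rho\,dx$ with $\rho\le\sqrt P$.

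For the reverse inequality we pair the pressure with the density, a device reminiscent of the compactness theory for compressible fluids [17]. Fix $0<\theta<1$ and choose $r_*$ with $\omega([\varepsilon,r_*])=\theta$. Then $r_*\to0$, and $a(r_*)\le C/\theta$ because $a$ is nonincreasing. Hence $u_{r_*}\to\rho$ weakly in $L^2$. For $r\ge r_*$, the semigroup property gives
$$
\int u_ru_{r_*}\,dx=a\Big(\frac{r+r_*}2\Big)\ge a(r).
$$
It follows that
$$
\int_{r_*}^1a\,d\omega\le\int\bar u\,u_{r_*}\,dx\le\int\sqrt{|\omega|P_N}\,u_{r_*}\,dx\longrightarrow\int\sqrt P\,\rho\,dx.
$$

By the weak maximal inequality [23], the set $U_N=\{\sup_{r>0}u_r>\theta^{-1/2}\}$ has measure at most $C\sqrt\theta$. Outside $U_N$ we have $u_r^2\le\theta^{-1/2}u_r$. Thus
$$
\int_\varepsilon^{r_*}a\,d\omega\le\int_{U_N}P_N\,dx+C\sqrt\theta.
$$
Add the last two estimates, and let first $N\to\infty$ and then $\theta\to0$. Since $(P_N)$ is equi-integrable, we get $\int P\le\int\sqrt P\,\rho$. Together with $0\le\rho\le\sqrt P$, this forces $P=\rho^2$. The conclusion follows from (4.5) and (4.7). ∎

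We now return to the energy (3.3), with the kernel (4.1). The weight $b$ converges in $C^1_{loc}$ as $N\to\infty$. In limit formulas, $b$ stands for its limit.

**Corollary 4.3.** *Assume that $\mathcal G+\sum_i|\nabla_{x_i}\mathcal G|$ is bounded along $X_N$, and that $D^2\mathcal G(X_N)\ge-\frac{\Theta_N}NI$ with $0\le\Theta_N=o(N^{2/d})$. Let $q_N\mu_{X_N}$ converge vaguely in $\mathbb R^d$. Then the limit has a density $\rho\in L^2_{loc}$, and*
$$
\sum_{i\ne j}g_{ij}\,\delta_{x_i}\to b^2\rho^2\,dx\quad\text{vaguely}.\tag{4.8}
$$
*Moreover, for every $\xi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$,*
$$
\sum_i\xi(x_i)\cdot\nabla_{x_i}\mathcal G\to-\frac12\int b^4\rho^2\operatorname{div}(b^{-2}\xi)\,dx.\tag{4.9}
$$

*Proof.* By Lemma 3.2, Proposition 4.2 applies to $\nu_N=q_N\zeta b\,\mu_{X_N}$ for every cutoff $\zeta$. This gives the density $\rho$, and
$$
\sum_{i\ne j}\zeta(x_i)\zeta(x_j)\,g_{ij}\to\int\zeta^2b^2\rho^2dx.
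$$
Distant pairs are negligible. Indeed, for every bounded set $U$ and every $t>0$, (4.2) and the bound $b(x)\le C(1+|x|)^\lambda$ imply
$$
\sum_{x_i\in U,\ |x_{ij}|\ge t}g_{ij}\le C_{U,t}\,\delta\to0.\tag{4.10}
$$
We may therefore replace $\zeta(x_j)$ by $\zeta(x_i)$. Since $\zeta$ is arbitrary, (4.8) follows.

Next choose $\zeta=1$ near the support of $\xi$. Differentiating (3.3) and using (4.10), we find
$$
\sum_i\xi(x_i)\cdot\nabla_{x_i}\mathcal G=\sum_{i\ne j}g_{ij}\,(\xi\cdot\nabla\log b)(x_i)-\mathcal S(\xi)+o(1).
$$
The limit is $\int b^2\rho^2\big(\xi\cdot\nabla\log b-\frac12\operatorname{div}\xi\big)dx$, which is (4.9). ∎

**Proof of Theorem 1.2.** Let $c_0$ be the coefficient of $|x|^{2s-d}$ in (4.1), and set
$$
F_N=\frac{c_0}{2N^2}E_{\lambda_N}(X_N),\qquad q_N=\min\{1,F_N^{-1/2}\}.
$$
The factor $q_N$ is needed because we do not yet know that $F_N$ is bounded. Along a subsequence, $q_N\to q_\infty$ and $\mu_{X_N}\to\mu$ weakly on $\mathbb S^d$.

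Choose two distinct poles which belong to none of the $X_N$. In both stereographic charts we have $\mathcal G=q_N^2F_N\le1$, $\nabla\mathcal G=0$ and $D^2\mathcal G\ge0$. So Corollary 4.3 applies. In a chart, the surface element is $dS=b^{-2}dx$. Hence $q_\infty\mu=f\,dS$ on the whole sphere, with $f=b^2\rho$ in each chart. By (4.8) and a partition of unity,
$$
q_N^2F_N\to\frac12\int_{\mathbb S^d}f^2\,dS.
$$
If $q_\infty=0$, then $f=0$ while the left side eventually equals $1$. Therefore $q_\infty>0$.

The left side of (4.9) vanishes, so $f^2$ is constant. It follows that $\mu=\sigma$ and $F_N\to1/(2|\mathbb S^d|)$. These limits do not depend on the subsequence. They also hold for global minimizers, which are stable, and this proves the assertion on the ratio. For $s=0$ we use $c_0=1/(|B_1|\log N)$. ∎

**End of the proof of Theorem 1.3.** Clearly $\Lambda\ge1$. If $\limsup_{\lambda\downarrow d}\Lambda(\lambda)>1$, we can select $\lambda_k\downarrow d$, $N_k\uparrow\infty$ and stable configurations whose energy ratios stay bounded away from $1$. This contradicts Theorem 1.2. ∎

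## 5. Particle approximation of the quadratic diffusion

We use the following uniqueness result [2, Theorem 11.2.5]. Let $\rho^0$ be a probability measure with finite second moment. Then (1.2) has exactly one distributional solution which is continuous on $[0,\infty)$ for the Wasserstein distance $W_2$ and satisfies
$$
\rho^2\in L^1_{loc}((0,\infty);W^{1,1}(\mathbb R^d)),\qquad\int\frac{|\nabla\rho^2|^2}\rho\,dx\in L^1_{loc}(0,\infty).\tag{5.1}
$$
This is the gradient flow solution.

**Proof of Theorem 1.4.** The energy $\mathcal G_N$ is (3.3) with $b=q=1$ and $s=0$. For $t>0$ and $k=\lceil t/\tau\rceil$, put
$$
\mu_N(t)=\mu_{X^k},\qquad v_i=\frac{x_i^k-x_i^{k-1}}\tau,\qquad j_N(t)=\frac1N\sum_iv_i\delta_{x_i^k},\qquad\mathcal D_N(t)=\frac1N\sum_i|v_i|^2.
$$
Summing the inequalities in (1.1) gives
$$
\sup_k\mathcal G_N(X^k)+\int_0^\infty\mathcal D_N\,dt\le C.\tag{5.2}
$$
In particular, $W_2(\mu_N(t),\mu_N(t'))\le C\sqrt{|t-t'|+\tau}$. By [2, Proposition 3.3.1], a subsequence converges narrowly at every time to a $W_2$-continuous curve $\rho(t)$ starting from $\rho^0$. By [2, Theorem 5.4.4], we may also assume that $j_N\,dt$ converges weakly on bounded time intervals to $v\rho\,dt$, with $\iint|v|^2d\rho\,dt\le C$.

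For $\varphi\in C_c^\infty(\mathbb R^d)$, Taylor's formula gives
$$
\int\varphi\,d(\mu_{X^k}-\mu_{X^{k-1}})=\tau\int\nabla\varphi\cdot dj_N(t)+O(\tau^2\mathcal D_N(t)).
$$
The errors sum to $O(\tau)$. Hence $\partial_t\rho+\operatorname{div}(\rho v)=0$ in distributions.

It remains to identify $\rho v$. Stability for $\Psi_k$ means that
$$
v_i=-N\nabla_{x_i}\mathcal G_N(X^k),\qquad D^2\mathcal G_N(X^k)\ge-\frac1{N\tau}I.
$$
Thus $\sum_i|\nabla_{x_i}\mathcal G_N|\le\sqrt{\mathcal D_N(t)}$, and $1/\tau=o(N^{2/d})$ by assumption. For fixed $t$, Corollary 4.3 therefore applies along every subsequence on which $\mathcal D_N(t)$ is bounded. By Fatou's lemma, such a subsequence exists for almost every $t$. At these times $\rho(t)$ is a density, and $\|\rho(t)\|_2\le C$ by (4.8) and (5.2).

Fix $\xi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ and set
$$
R_N(t)=\int\xi\cdot dj_N(t)-\frac12\int\rho(t)^2\operatorname{div}\xi\,dx.
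$$
By symmetrization, the first term is at most $d\,\|\nabla\xi\|_\infty\,\mathcal G_N$ in absolute value, so $R_N$ is uniformly bounded. By (4.9), for every $K>0$,
$$
R_N(t)\,\mathbf 1_{\{\mathcal D_N(t)\le K\}}\to0\qquad\text{for almost every }t.
$$
The set $\{\mathcal D_N>K\}$ has measure at most $C/K$. Hence $R_N\to0$ in $L^1(0,T)$ for every $T>0$.

This proves that $\rho v=-\frac12\nabla\rho^2$. So $\rho$ solves (1.2) and satisfies (5.1). By uniqueness, the whole sequence converges. ∎

## 6. Comments and open problems

- For fixed $\lambda>d$ we have not decided whether $\Lambda(\lambda)=1$, or whether stable configurations equidistribute. The leading term of the energy then depends on the arrangement of nearest neighbors, and Step 2 of Proposition 4.2 fails.

- Theorem 1.2 is proved by compactness and gives no rate. By analogy with Theorem 1.1, one may ask whether $E_d(X)-\mathcal E_d(N)=O(N^2)$ for all stable configurations.

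- Sections 3 and 4 are local, but they use the exact behavior of distances under stereographic projection. An extension to general manifolds would require kernels with variable coefficients.

- Theorem 1.4 does not cover the flow in continuous time. Its trajectories may stay near unstable equilibria, where the required lower bound on the Hessian is not available.

## Appendix

**Proof of Lemma 3.2.** The first inequality is clear. We use the bounds $|\nabla b|+|D^2b|\le Cb$ and $|x|^k|D^kV|\le CV$ for $k=1,2$. Write $\zeta_i=\zeta(x_i)$. Since $|\zeta_i-\zeta_j|\le C|x_{ij}|$, we have
$$
\Big|\sum_{j\ne i}m_im_j\nabla V(x_{ij})-\zeta_i^2\,\nabla_{x_i}\mathcal G\Big|\le C\sum_{j\ne i}g_{ij}.
$$
Summing over $i$ gives the bound on $\mathcal A$.

Now fix $z$ and a unit vector $e$. Let $\mathcal G''$ be the second derivative of $\mathcal G$ at $t=0$ along $x_i+t\phi_i(z)e$. By assumption, $\mathcal G''\ge-\frac{\Theta_2}N\sum_i\phi_i^2$. If $\phi_i\ne\phi_j$, one of the two points lies in $B_\ell(z)$, and then $|\zeta_i\zeta_j-\zeta(z)^2|\le C(\ell+|x_{ij}|)$. The Leibniz rule therefore gives
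$$
\Big|\frac12\sum_{i\ne j}m_im_j\,\partial_e^2V(x_{ij})(\phi_i-\phi_j)^2-\zeta(z)^2\mathcal G''\Big|\le C\sum_{i\ne j}g_{ij}\,r_{ij}(z),
$$
where
$$
r_{ij}=\phi_i^2+\phi_j^2+(|\phi_i|+|\phi_j|)\frac{|\phi_i-\phi_j|}{|x_{ij}|}+(\ell+|x_{ij}|)\frac{(\phi_i-\phi_j)^2}{|x_{ij}|^2}.
$$
This bound does not depend on $e$, so
$$
\psi\le\frac{\Theta_2}N\sum_i\phi_i^2+C\sum_{i\ne j}g_{ij}\,r_{ij}.
$$
By (3.1) and the Cauchy–Schwarz inequality, $\int r_{ij}\,dz\le C\ell$. Integration in $z$ gives the bound on $\mathcal B_\ell$. ∎

**Proof of Lemma 4.1.** By the Hahn–Banach and Riesz representation theorems,
$$
\nabla P_N=\operatorname{div}A_N+f_N,
$$
where the matrix-valued measures $A_N$ have mass at most $C\eta_N$, and the vector-valued measures $f_N$ have bounded mass. After a mollification which changes $P_N$ by $o(1)$ in $L^1$, we may assume that $P_N$, $A_N$ and $f_N$ belong to $L^1\cap L^2$. Then $P_N=h_N+y_N$, with
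$$
h_N=(1-\Delta)^{-1}(P_N-\operatorname{div}f_N),\qquad y_N=-(1-\Delta)^{-1}\operatorname{div}\operatorname{div}A_N.
$$
The kernel of $(1-\Delta)^{-1}$ belongs to $W^{1,1}$, so $(h_N)$ is relatively compact in $L^1_{loc}$. The sequence $(y_N)$ tends to zero in distributions. It also tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals [23].

Since $P_N\ge0$, we have $(y_N)_-\le|h_N|$. Vitali's theorem then gives $(y_N)_-\to0$ in $L^1_{loc}$. For every nonnegative $\varphi\in C_c^\infty(\mathbb R^d)$,
$$
\int\varphi|y_N|\,dx=\int\varphi\,y_N\,dx+2\int\varphi\,(y_N)_-\,dx\to0.
$$
Thus $y_N\to0$ in $L^1_{loc}$, and the lemma follows. ∎
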